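\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calV}{\mathcal V}
\newcommand{\calE}{\mathcal E}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\cost}{\operatorname{cost}}

\title{Magnetic ground states: Degeneracy Costs Flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact oriented surface, we bound the ground state multiplicity of a magnetic Schr\"odinger operator linearly in the total flux, uniformly over all metrics and scalar potentials. This proves a conjecture of Colin de Verdi\`ere in the form left open by Erd\H{o}s. By cancelling tunneling amplitudes with small auxiliary wells, we show that every magnetic field attains this linear order, and that in dimension three or more every nonzero field admits every multiplicity.
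\end{abstract}

\section{Introduction}

The lowest eigenvalue of a non-magnetic Schr\"odinger operator on a compact connected manifold is simple, whatever the potential. On a surface the higher eigenvalues are constrained as well: their multiplicities are bounded in terms of their index and the genus alone \cite{Che76,Bes80}. In higher dimensions no such bound holds \cite{CdV87}.

With a \emph{magnetic field}, the ground state itself may be degenerate. On the round sphere, a constant field of flux $2\pi n$ gives multiplicity $n+1$. Colin de Verdi\`ere and Torki \cite{CT93}, and Besson, Colbois and Courtois \cite{BCC98}, showed that topology does not limit the multiplicity. The second paper also gives an upper bound involving the curvature. Colin de Verdi\`ere conjectured that on a surface the multiplicity is controlled by the total flux $\int|B|$. Erd\H{o}s \cite{Erd02} proved this in the absence of a scalar potential, with constants depending on the metric. His proof goes through an upper bound on the ground state energy and is not uniform in the potential. The case of an arbitrary potential is recorded as open in \cite{Erd07}. For planar domains with no field and half-integer fluxes through the holes, bounds independent of the potential follow from the study of nodal lines \cite{HHOO99}. That method needs real eigenfunctions, which a general field does not have.

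Recent work shows how delicate the dependence on the potential is. Fefferman, Shapiro and Weinstein \cite{FSW25} added exponentially small wells, which they call \emph{sophons}, to a double well in a strong constant field. Tunneling through the sophons dominates, and it can be made to cancel exactly, so that the ground state is doubly degenerate. See \cite{BFG26} for a version with a fixed potential, and \cite{HS87} for earlier cancellations between two tunneling paths. In this paper we determine, up to constants, how much degeneracy a potential can extract from a \emph{given} field.

Here is the setting. Let $M$ be a compact connected Riemannian manifold of dimension $\nu\ge2$, possibly with smooth boundary. Let $L\to M$ be a Hermitian line bundle with a smooth unitary connection $\nabla$. In a local unit frame $\nabla=d-iA$, and $B=dA$ is the magnetic field. For $V\in C^\infty(M;\RR)$ we consider
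\[
H_V=\nabla^*\nabla+V ,\qquad \mathfrak q_V(u)=\int_M|\nabla u|^2+V|u|^2 ,
\]
with either Dirichlet or Neumann boundary conditions. We write $m(V)$ for the complex dimension of the lowest eigenspace of $H_V$.

When $\nu=2$ we assume that $M$ is oriented, and denote its genus by $g$. Let $e^{i\alpha_j}$, with $|\alpha_j|\le\pi$, be the holonomies around the boundary circles, if there are any. We measure the field by
\begin{equation}\label{eq:flux}
\Phi:=\int_M|B|+\sum_j|\alpha_j|,\qquad \Phi_\pm:=\int_MB_\pm,\qquad \Phi_*:=\max(\Phi_+,\Phi_-),
\end{equation}
where $B_\pm$ are the positive and negative parts of $B$. None of these numbers involves the metric.

\begin{thm}\label{thm:main}
Let $M$, $L$ and $\nabla$ be as above.
\begin{enumerate}
\item \emph{The flux bounds the multiplicity.} If $\nu=2$, then for every $V$,
\[
m(V)\ \le\ 2\Big\lfloor\frac{\Phi}{2\pi}+C_g\Big\rfloor+1,\qquad C_g:=2(2g)^{7/2}.
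\]
In particular, $m(V)\le \Phi/\pi+1$ in genus zero.
\item \emph{Every field attains linear order.} If $\nu=2$, $m\ge2$ and $(2m-3)\pi<\Phi_*$, then $m(V)=m$ for some $V$.
\item \emph{The threshold for degeneracy is $\pi$.} Let $M$ be a topological sphere or disc. If $\Phi_*<\pi$, then the ground state is simple for every $V$. If $\Phi_*>\pi$, then it is degenerate for some $V$.
\item \emph{There is no bound in higher dimensions.} If $\nu\ge3$ and $B\not\equiv0$, then for every $m\ge2$ there is a $V$ with $m(V)=m$.
\end{enumerate}
\end{thm}

On a closed surface, Parts 1 and 2 give, for every magnetic field,
\begin{equation}\label{eq:twosided}
\frac1{4\pi}\int_M|B|+\frac12\ \le\ \max_V m(V)\ \le\ \frac1\pi\int_M|B|+1+2C_g .
\end{equation}

\paragraph{The mechanism, informally.}
In \cite{FSW25} the hopping coefficient is dominated by two routes through sophons. It is essentially proportional to the cosine of half the flux between them. Our constructions draw a lesson from this.

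The lesson is that small wells control hopping coefficients, including their phases. A well of strength $t$ at a point $v$ changes the hopping between two states $\psi,\psi'$ by $t\,\overline{\psi(v)}\psi'(v)$, and a continuity argument can turn an approximate cancellation into an exact one. For multiplicity $m$, all $m(m-1)/2$ complex coefficients must vanish at once. We place $m$ states on nested rings and join neighboring rings by many routes whose phases cancel. We then show that sophons at the junctions control every coefficient independently. In a weak field there is no Gaussian decay to select the routes, so a barrier does this instead. In dimension three a route may wind many times, and can collect any phase from any nonzero field. This gives Parts 2 and 4.

In the cosine above, a cancellation uses up flux $\pi$. Part 1 resembles a converse to this, and needs a separate argument. A large eigenspace contains a state with a zero of high order $k$. On a small circle around the zero, this state reverses its sign $2k$ times. We show that on a surface each reversal needs its own flux $\pi$. If less is available, a minimum cut argument changes the phase of the state so as to undo part of the cancellation, without increasing its gradient anywhere outside the circle. The energy inside the circle can then be lowered, which is impossible for a ground state. The modulus is unchanged outside the circle, and this is why $V$ plays no role.

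\paragraph{Consequences and open questions.}
By Part 3, exact absence of tunneling in a disc with a constant field is impossible if the total flux is below $\pi$, whatever the shape of the wells. An exactly degenerate ground state can be produced as soon as the flux exceeds $\pi$. For a planar domain with $h$ holes, Part 1 gives $m(V)\le \pi^{-1}\int|B|+h+2$ for arbitrary fluxes through the holes. We do not determine the best coefficient of $\Phi$, which lies between $1/2\pi$ and $1/\pi$, and we do not expect the power of $g$ to be optimal. We do not treat the case $\Phi_*=\pi$ of Part 3, or higher eigenvalues.

\paragraph{Other borrowed ideas.}
Bounding multiplicities by orders of vanishing goes back to \cite{Che76,Bes80}. Transferring a stable multiplicity from a graph to a manifold is the method of \cite{CdV87,CdV88}, and limits of thin magnetic networks are studied in \cite{RS01}. Reading phase differences as a flow on the dual graph is classical for the XY model and in phase unwrapping \cite{Cos98}. Homology classes of feasible flows on surfaces are studied in \cite{CEN12}. Lattice width has been applied to them by Bang, Dvo\v{r}\'ak, Heath and Lidick\'y in work on graph coloring.

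\paragraph{Organization.}
Section \ref{sec:roadmap} divides the proof into eight steps and deduces Theorem \ref{thm:main} from them. Steps 1--4 construct degenerate ground states, and Steps 5--8 prove the upper bound. Section \ref{sec:implement} supplies the deferred proofs. The appendices state the standard facts that we use about flows, lattices and zeros of eigenfunctions.

\paragraph{Notation and conventions.}
\begin{enumerate}
\item Graphs are finite. Each edge $e$ is oriented, from $e_-$ to $e_+$.
\item For $t\in\RR^{\calV}$, $\diag(t)$ is the Hermitian form $x\mapsto\sum_vt_v|x_v|^2$ on $\CC^\calV$. We identify Hermitian forms with matrices.
\item The angle $\angle(\xi,\xi')\in[0,\pi]$ between nonzero vectors of a complex line is $|\arg(\xi'/\xi)|$.
\item On a surface we put
\begin{equation}\label{eq:Theta}
\Lambda:=4\pi(2g)^{5/2},\qquad \Theta:=\Phi+2g\Lambda=\Phi+2\pi C_g .
\end{equation}
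\end{enumerate}

\section{The proof of Theorem \ref{thm:main}}\label{sec:roadmap}

\subsection{Roadmap, Step 1: A network with vanishing hopping}

A \emph{network} is a connected graph $\Gamma$, with vertex set $\calV$, whose edges carry weights $\omega_e>0$ and phases $U_e$, $|U_e|=1$. Its energy is
\[
q_U(x)=\sum_e\omega_e\,|x(e_+)-U_e\,x(e_-)|^2,\qquad x\in\CC^\calV .
\]
The holonomy of a cycle is the product of the phases along it. An edge traversed backwards contributes $\overline{U_e}$.

\begin{prop}[Ring network]\label{prop:rings}
Let $m\ge2$ and $(2m-3)\pi<\phi\le(2m-2)\pi$. There are a plane network $(\Gamma,\omega,U^\circ)$ and $t^\circ\in\RR^\calV$ with the following properties.
\begin{enumerate}
\item[(N1)] The counterclockwise holonomy around each bounded face $f$ is $e^{i\beta_f}$, where $\beta_f\ge0$ and $\sum_f\beta_f=\phi$.
\item[(N2)] The form $q^\circ:=q_{U^\circ}+\diag(t^\circ)$ is nonnegative, and its kernel $E$ has dimension $m$.
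\item[(N3)] Every Hermitian form on $E$ is the restriction of $\diag(t)$ for some $t\in\RR^\calV$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{sec:rings}. We think of $t_v$ as the strength of a sophon at $v$. Property (N3) says that the sophons control all the on-site energies and hopping coefficients of the $m$ states.

\subsection{Roadmap, Step 2: Sophons make the cancellation exact}

\begin{lem}\label{lem:exact}
Assume (N2) and (N3). There is $\eta>0$ with the following property. Let $S(t)$, $|t|\le1$, be a continuous family of Hermitian forms on $\CC^\calV$ with
\[
\|S(t)-q^\circ-\diag(t)\|\le\eta .
\]
Then for some $t$ the form $S(t)$ is nonnegative and has a kernel of dimension $m$.
\end{lem}

\begin{proof}
Let $R$ be a linear right inverse of $t\mapsto\diag(t)|_E$. Let $X$ be a Hermitian form on $E$ with $\|X\|\le s$, and put $\eta=s/2$. For small $s$, the block of $S(RX)$ on $E^\perp$ is uniformly positive, and the off-diagonal blocks are $O(s)$. The Schur complement $F(X)$ on $E$ is therefore continuous in $X$, and
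\[
\|F(X)-X\|\le\eta+Cs^2\le s .
\]
By Brouwer's theorem, $X\mapsto X-F(X)$ has a fixed point in the ball $\|X\|\le s$. There $F(X)=0$, and $t=RX$ has the required property.
\end{proof}

\subsection{Roadmap, Step 3: Drawing the network in a given field}

Suppose that $\Gamma$ is embedded in the interior of $M$, with smooth arcs as edges. The bundle $L$ is trivial near $\Gamma$. In a unit frame there, parallel transport along an edge $e$ is multiplication by $U_e=\exp(i\int_eA)$.

\begin{prop}\label{prop:draw}
Let $\Gamma$ be the network of Proposition \ref{prop:rings}. Assume either that $\nu=2$ and $\Phi_+>\phi$, or that $\nu\ge3$ and $B\not\equiv0$. Then the embedding and the frame can be chosen so that $\max_e|U_e-U_e^\circ|$ is as small as we wish.
\end{prop}

The proof is in Section \ref{sec:draw}.

\subsection{Roadmap, Step 4: From the network to a potential}

\begin{prop}\label{prop:realize}
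Fix an embedded graph $\Gamma$, a frame, weights $\omega_e$, and $T>0$. For small $\eps>0$ and $|t|\le T$ there are smooth real potentials $V_{\eps,t}$ and Hermitian forms $S_\eps(t)$ on $\CC^\calV$ such that:
\begin{enumerate}
\item $S_\eps(t)$ is continuous in $t$, and $S_\eps(t)\to q_U+\diag(t)$ uniformly as $\eps\to0$;
\item if $S_\eps(t)$ is nonnegative with a kernel of dimension $m\ge1$, then $m(V_{\eps,t})=m$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{sec:realize}.

\begin{proof}[Proof of Parts 2 and 4 of Theorem \ref{thm:main}]
If $\nu=2$, we may reverse the orientation if necessary and assume $\Phi_*=\Phi_+$. We then choose $\phi<\Phi_+$ in Proposition \ref{prop:rings}. If $\nu\ge3$, we take any admissible $\phi$. Let $\eta$ be given by Lemma \ref{lem:exact}. By Proposition \ref{prop:draw}, we can embed $\Gamma$ so that $\|q_U-q_{U^\circ}\|\le\eta/2$. For small $\eps$, Lemma \ref{lem:exact} then applies to the family $t\mapsto S_\eps(t^\circ+t)$. Proposition \ref{prop:realize} gives the potential.
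\end{proof}

\subsection{Roadmap, Step 5: Undoing cancellations on a graph}

We turn to the upper bound. Let $X$ be a closed connected oriented surface of genus $g$. Suppose that it is divided into finitely many polygons, called faces, and that every edge borders two distinct faces. For a real function $c$ on the edges, $dc(f)$ is the signed sum of $c$ around the face $f$. For a function $\theta$ on the vertices, $d\theta(e)=\theta(e_+)-\theta(e_-)$. We call $c$ and $a$ \emph{gauge equivalent} if
\[
c_e\equiv a_e-d\theta(e)\pmod{2\pi}\qquad\text{for some real $\theta$ and all $e$.}
\]
Fix a face $o$, and let $\Sigma$ be the set of its edges.

\begin{prop}\label{prop:graph}
Let $a$ be a real function on the edges. Suppose that $da(f)\equiv\beta_f \pmod{2\pi}$ for all $f\ne o$, where $\sum_{f\ne o}|\beta_f|\le\Phi$. Then $a$ is gauge equivalent to a function $c$ with
\[
|c_e|\le|a_e|\quad\text{for every edge $e$},\qquad\qquad \sum_{e\in\Sigma}|c_e|\le\Theta .
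\]
\end{prop}

This is the main step of the upper bound. It is proved in Section \ref{sec:graph}.

\subsection{Roadmap, Step 6: Undoing cancellations on the surface}

Let $\nu=2$, let $D$ be a smooth closed disc in the interior of $M$, and let $\Omega=M\setminus\operatorname{int}D$. Let $x_j$, $j\in\ZZ/n\ZZ$, be $n\ge2$ points in cyclic order on $\partial D$. Let $\Pi_j$ be parallel transport along $\partial D$ from $x_j$ to $x_{j+1}$.

\begin{prop}\label{prop:surface}
Let $\psi$ be a smooth section on $\Omega$ with $\psi(x_j)\ne0$ for all $j$. There is a Lipschitz section $\tilde\psi$ on $\Omega$ such that:
\begin{enumerate}
\item $|\tilde\psi|=|\psi|$ everywhere;
\item $|\nabla\tilde\psi|\le|\nabla\psi|$ almost everywhere in $\Omega$, and the same inequality holds for the tangential covariant derivatives almost everywhere on $\partial D$;
\item $\sum_j\angle\big(\Pi_j\tilde\psi(x_j),\tilde\psi(x_{j+1})\big)\le\Theta$.
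\end{enumerate}
\end{prop}

The proof is in Section \ref{sec:surface}. Nothing is assumed about the zero set of $\psi$ away from the points $x_j$.

\subsection{Roadmap, Step 7: The order of a zero of a ground state}

\begin{prop}\label{prop:order}
Let $\nu=2$. If a ground state $\psi$ of $H_V$ vanishes to order exactly $k\ge1$ at an interior point $p$, then $2\pi k\le\Theta$.
\end{prop}

\begin{proof}
Use an isothermal coordinate $z$ centered at $p$, and a unit frame near $p$. By Lemma \ref{lem:zeros}, $r^{-k}\psi(rz)$ converges in $C^1$ on the unit disc, as $r\to0$, to a nonzero polynomial $\alpha z^k+\beta\bar z^k$. Let
\[
P(\varphi)=\alpha e^{ik\varphi}+\beta e^{-ik\varphi}.
\]
Choose $\varphi_0$ with $P(\varphi_0)\ne0$, and put $\varphi_j=\varphi_0+j\pi/k$. Then $P(\varphi_j)\neq0$ for all $j$.

For small $r$, apply Proposition \ref{prop:surface} to $D_r=\{|z|\le r\}$ and the $2k$ points $re^{i\varphi_j}$. Call the resulting section $\tilde\psi_r$, and put
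\[
h_r(\varphi)=r^{-k}\tilde\psi_r(re^{i\varphi}).
\]
Since $A(\partial_\varphi)=O(r)$, we have $|h_r|\to|P|$ uniformly and $|h_r'|\le|P'|+o(1)$. Along a sequence $r\to0$, the functions $h_r$ therefore converge uniformly and in $H^{1/2}$ to a Lipschitz function $h$ with $|h|=|P|$ and $|h'|\le|P'|$. In terms of Fourier coefficients, with $N:=|\alpha|^2+|\beta|^2$,
\begin{equation}\label{eq:moments}
\sum_n|\hat h_n|^2=N,\qquad \sum_nn^2|\hat h_n|^2\le k^2N .
\end{equation}

Let $u_r$ equal $\tilde\psi_r$ outside $D_r$. Inside $D_r$, let it be the harmonic extension of its boundary values, in our coordinate and frame. Then $u_r$ belongs to the form domain, since $|u_r|=|\psi|$ near $\partial M$. After adding a constant to $V$, we may assume that $\mathfrak q_V\ge0$ and $\mathfrak q_V(\psi)=0$. Outside $D_r$, the integrand of $\mathfrak q_V(u_r)$ is at most that of $\mathfrak q_V(\psi)$. Hence
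\[
\int_{D_r}|\nabla u_r|^2+V|u_r|^2\ \ge\ \int_{D_r}|\nabla\psi|^2+V|\psi|^2 .
\]
Divide by $2\pi r^{2k}$ and let $r\to0$. The Dirichlet integral is conformally invariant, and the terms containing $A$ or $V$ are $O(r)$ after rescaling. We obtain
\[
\sum_n|n|\,|\hat h_n|^2\ge kN .
\]
Together with \eqref{eq:moments}, this gives $\sum_n(|n|-k)^2|\hat h_n|^2\le0$. So $h$ contains only the frequencies $\pm k$, and therefore $h(\varphi_{j+1})=-h(\varphi_j)\ne0$.

In our frame $\Pi_j\to1$ as $r\to0$. Each of the $2k$ angles in Proposition \ref{prop:surface}(3) thus tends to $\pi$, and $2\pi k\le\Theta$.
\end{proof}

\begin{rem}
In genus zero the inequality is sharp. For a constant field of flux $2\pi k$ on the round sphere, the ground states are the holomorphic sections, and one of them has a zero of order $k$.
\end{rem}

\subsection{Roadmap, Step 8: Counting ground states}

\begin{proof}[Proof of Parts 1 and 3 of Theorem \ref{thm:main}]
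Fix an interior point $p$. Let $E_j$ be the space of ground states that vanish at $p$ to order at least $j$. Clearly $\dim E_0/E_1\le1$. By Lemma \ref{lem:zeros}, $\dim E_j/E_{j+1}\le2$ for $j\ge1$, and no nonzero ground state vanishes to infinite order. By Proposition \ref{prop:order}, $E_j=\{0\}$ for $j>\Theta/2\pi$. Thus $m(V)\le1+2\lfloor\Theta/2\pi\rfloor$, which is Part 1.

On a sphere, $\Phi=\Phi_++\Phi_-\le2\Phi_*$. On a disc, Stokes' theorem gives $|\alpha_1|\le|\Phi_+-\Phi_-|$, and again $\Phi\le2\Phi_*$. If $\Phi_*<\pi$, Part 1 therefore gives $m(V)=1$. If $\Phi_*>\pi$, Part 2 applies with $m=2$.
\end{proof}

\section{Implementation of the roadmap of Section \ref{sec:roadmap}}\label{sec:implement}

\subsection{The ring network; proof of Proposition \ref{prop:rings}}\label{sec:rings}

Put $N=2m$. The vertices are the pairs $(r,j)$ with $0\le r\le m-1$ and $j\in\ZZ/N\ZZ$. They are drawn counterclockwise on concentric rings, with $r=0$ innermost. Let
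\[
\phi_r=2\pi r\quad(r\le m-2),\qquad \phi_{m-1}=\phi .
\]
The ring edge from $(r,j)$ to $(r,j+1)$ has weight $1$ and phase $e^{i\phi_r/N}$. The spoke from $(r,j)$ to $(r+1,j)$ has a small weight $\tau>0$ and phase $1$. The central face has $\beta_f=0$. Each of the $N$ faces between rings $r$ and $r+1$ has $\beta_f=(\phi_{r+1}-\phi_r)/N$. This proves (N1).

\subsubsection*{The kernel}
We take $t^\circ_{(r,j)}=t_r$ independent of $j$. On functions $x(r,j)=y_re^{2\pi inj/N}$, the form $q^\circ$ then reduces to the real Jacobi matrix
\[
J_n=\diag\big(\lambda_r(n)+t_r\big)_r+\tau\Delta,\qquad \lambda_r(n)=\big|e^{2\pi in/N}-e^{i\phi_r/N}\big|^2 .
\]
Here $n\in\ZZ/N\ZZ$, and $\Delta\ge0$ is the Laplacian of the path with $m$ vertices. Since $|\phi_r-2\pi r|<\pi$,
\[
\gamma_{n,r}:=\lambda_r(n)-\lambda_r(r)>0\qquad\text{for }n\ne r .
\]
Start from $\tau=0$ and $t_r=-\lambda_r(r)$. For $0\le n\le m-1$, the matrix $J_n$ has the simple lowest eigenvalue $0$, and its derivative in $t_r$ is $\delta_{nr}$. The remaining $J_n$ are positive definite. By the implicit function theorem, there are $t_r(\tau)=-\lambda_r(r)+O(\tau)$ for which all $m$ of these lowest eigenvalues remain $0$. This proves (N2) for small $\tau$. The kernel is spanned by
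\[
\psi^n(r,j)=y^n_r\,e^{2\pi inj/N},\qquad 0\le n\le m-1,
\]
where $y^n$ is real and $y^n_n=1$.

\subsubsection*{Control by the sophons}
For $r\neq n$, the eigenvalue equation reads
\[
(\gamma_{n,r}+O(\tau))\,y^n_r=\tau\,(y^n_{r-1}+y^n_{r+1}),
\]
with terms outside the path omitted. Solving inward from the two ends of the path gives
\[
y^n_r=\tau^{|r-n|}\big(K_{n,r}+O(\tau)\big),\qquad K_{n,r}>0 .
\]
Fix $0\le s\le m-1$ and consider the vectors $(\tau^{-s}y^n_ry^{n+s}_r)_r$ for $0\le n\le m-1-s$. As $\tau\to0$, the $n$-th vector tends to a vector whose support is exactly $\{n,\dots,n+s\}$. These limits are linearly independent, and so are the vectors themselves for small $\tau$.

The product $\overline{\psi^n}\psi^{n'}$ has angular frequency $n'-n$. The possible frequencies, from $-(m-1)$ to $m-1$, are distinct modulo $N$. Hence the $m^2$ functions $\overline{\psi^n}\psi^{n'}$ on $\calV$ are linearly independent. If (N3) failed, a nonzero Hermitian matrix would be orthogonal to all the matrices
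\[
\Big(\sum_vt_v\,\overline{\psi^n(v)}\,\psi^{n'}(v)\Big)_{n,n'},\qquad t\in\RR^\calV .
\]
That would be a linear relation among the products. This proves (N3). \qed

\subsection{The embedding; proof of Proposition \ref{prop:draw}}\label{sec:draw}

Let $\delta>0$ be small.

\subsubsection*{Surfaces}
By Vitali's covering theorem, the interior set $\{B>0\}$ contains finitely many disjoint smooth closed discs, each of flux less than $\delta$, whose total flux is as close to $\Phi_+$ as we like. Since $\Phi_+>\sum_f\beta_f$, we can assign some of these discs to the bounded faces of $\Gamma$ so that the flux assigned to each $f$ is within $\delta$ of $\beta_f$.

Join the chosen discs in a chain by disjoint arcs, and take a thin neighborhood of the result. This is a disc $D'$ in the interior of $M$. We take it so thin that $\int|B|<\delta$ over the part of $D'$ outside the chosen discs.

Any two ordered families of equally many disjoint closed discs inside a disc are related by an orientation preserving diffeomorphism. We can therefore draw $\Gamma$ in $D'$, preserving orientation, with each chosen disc inside its assigned face. The flux through each bounded face $f$ is then within $2\delta$ of $\beta_f$.

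Choose the frame so that $U_e=U_e^\circ$ on a spanning tree. The boundaries of the bounded faces generate all cycles, so $U_e=U_e^\circ+O(\delta)$ on the other edges.

\subsubsection*{Higher dimensions}
Since $B\not\equiv0$, some small interior loop has holonomy $e^{i\alpha}$ with $0<|\alpha|<\delta$. Place the vertices at distinct interior points, and choose a unit vector of $L$ at each. For an edge $e$, take a path that runs from $e_-$ to the loop, circles it a suitable number of times, and continues to $e_+$. We can arrange that its parallel transport is within $\delta$ of $U_e^\circ$.

Round the corners to get smooth immersed paths. Since $\nu\ge3$, a $C^1$-small perturbation makes them embedded, and disjoint except at their endpoints. These changes affect the transports as little as we wish. Finally, extend the chosen unit vectors to a frame near $\Gamma$. \qed

\subsection{The potential; proof of Proposition \ref{prop:realize}}\label{sec:realize}

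Constants in this subsection do not depend on $\eps$ or $t$. Near $\Gamma$ we identify sections with functions by means of the frame.

Let $D_v$ be the geodesic ball of radius $2\eps$ about $v$. Let $\ell_e$ be the length of $e$, and let $Y$ be the ball of radius $\eps$ in $\RR^{\nu-1}$. Let $T_e$ be the normal tube of radius $\eps$ about $e$, with Fermi coordinates $(s,y)\in[0,\ell_e]\times Y$. Put
\[
\rho^0=\eps^{1-\nu}\sum_v\mathbf 1_{D_v}+\sum_e\frac{\omega_e\ell_e}{|Y|}\,\mathbf 1_{T_e}.
\]
Choose a smooth function $\rho>0$, constant near $\partial M$, with $\rho\ge\rho^0$ and $\int(\rho-\rho^0)\le\eps$. For the sophons, choose $\chi_v\in C_c^\infty(D_v)$ with $0\le\chi_v\le C\eps^{-\nu}$ and $\int\chi_v=1$. On the form domain, define
\[
\calE(u)=\int\rho|\nabla u|^2,\qquad Q_t(u)=\calE(u)+\sum_vt_v\int\chi_v|u|^2,\qquad (Ju)_v=\int\chi_vu .
\]
Integration by parts gives
\begin{equation}\label{eq:transform}
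Q_t(u)=\mathfrak q_{V_{\eps,t}}(\sqrt\rho\,u),\qquad V_{\eps,t}:=\frac{\operatorname{div}\operatorname{grad}\sqrt\rho}{\sqrt\rho}+\frac1\rho\sum_vt_v\chi_v .
\end{equation}

\subsubsection*{Estimates at the vertices}
Let $Z$ be either $D_v$ or the end face at $v$ of one of the tubes. By the scaled Poincar\'e and trace inequalities, the mean of $|u-(Ju)_v|^2$ over $Z$ is at most $C\eps^{2-\nu}\int_{D_v}|du|^2$. We insert $|du|\le|\nabla u|+C|u|$, and absorb the resulting term using the case $Z=D_v$. This gives
\begin{equation}\label{eq:poincare}
\frac1{|Z|}\int_Z|u-(Ju)_v|^2\le C\eps\big(\calE(u)+|Ju|^2\big).
\end{equation}
In particular,
\begin{equation}\label{eq:Qt}
\big|Q_t(u)-\calE(u)-\diag(t)(Ju)\big|\le C\eps\big(\calE(u)+|Ju|^2\big).
\end{equation}

If $\calE(u)=0$ and $Ju=0$, then $u$ is parallel and vanishes on $D_v$, so $u=0$. By Rellich's theorem, $\calE(u)+|Ju|^2$ is therefore equivalent to the squared $H^1$ norm, for each fixed $\eps$. By \eqref{eq:Qt}, $Q_t$ is coercive on $\ker J$. Consequently
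\[
S_\eps(t)(x):=\min\{Q_t(u):Ju=x\}
\]
is a Hermitian form in $x$, continuous in $t$, with a unique minimizer $u_x$ that is linear in $x$. Moreover,
\[
Q_t(u)=S_\eps(t)(Ju)+Q_t(u-u_{Ju}).
\]
Thus $Q_t\ge0$ whenever $S_\eps(t)\ge0$, and their kernels then have the same dimension. With \eqref{eq:transform}, this proves assertion 2. By \eqref{eq:Qt}, assertion 1 will follow once we show that $S_\eps(0)\to q_U$.

\subsubsection*{Lower bound}
Parallel transport along the curve $s\mapsto(s,y)$ in $T_e$ is multiplication by a number $U_{e,y}=U_e+O(\eps)$. By the Cauchy--Schwarz inequality,
\[
|u(\ell_e,y)-U_{e,y}\,u(0,y)|^2\le(1+C\eps)\,\ell_e\int_0^{\ell_e}|\nabla u(s,y)|^2\,ds .
\]
Average over $y$, multiply by $\omega_e$, and sum over $e$. Using \eqref{eq:poincare} on the end faces, we find
\[
q_U(Ju)\le(1+C\sqrt\eps)\,\calE(u)+C\sqrt\eps\,|Ju|^2 .
\]
Hence $\liminf S_\eps(0)(x)\ge q_U(x)$.

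\subsubsection*{Upper bound}
Fix $x$ and $\delta>0$. Among functions $f$ on $e$ with end values $x(e_\pm)$, the minimum of $\ell_e\int|\nabla_sf|^2ds$ is $|x(e_+)-U_ex(e_-)|^2$. Choose a smooth $f$ that is constant near both ends and comes within $\delta$ of this minimum. Extend it near $e$ by
\[
F(s,y)=f(s)\big(1+i\,\zeta(s)\,A^\perp(s)\cdot y\big).
\]
Here $A^\perp$ is the normal part of $A$ along $e$. The cutoff $0\le\zeta\le1$ vanishes near the ends and equals $1$ outside a set of very small length. On $e$, the normal covariant derivative of $F$ is $-i(1-\zeta)A^\perp f$, so we can make its $L^2$ norm as small as we wish.

These extensions agree with the constant $x_v$ near each vertex $v$. After a cutoff away from $\Gamma$, they define a smooth section $F$ that is supported in the interior and independent of $\eps$. For small $\eps$ we have $JF=x$, and
\[
\lim_{\eps\to0}\calE(F)=\sum_e\omega_e\ell_e\int_e|\nabla F|^2\,ds\le q_U(x)+C\delta .
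\]
Hence $\limsup S_\eps(0)(x)\le q_U(x)$. Pointwise convergence of Hermitian forms on $\CC^\calV$ implies convergence in norm, so the proof is complete. \qed

\subsection{The minimum cut; proof of Proposition \ref{prop:graph}}\label{sec:graph}

The functions $c$ that are gauge equivalent to $a$ and satisfy $|c_e|\le|a_e|$ form a compact set. Replace $a$ by a member of this set that minimizes $\sum_\Sigma|c_e|$. The hypothesis on $da$ is unchanged. Suppose, for a contradiction, that $\sum_\Sigma|a_e|>\Theta$. Fix $\kappa\in[\frac12,1)$ with
\begin{equation}\label{eq:kappa}
\kappa\sum_{e\in\Sigma}|a_e|>\Theta .
\end{equation}
Give each edge the capacity
\[
l_e=\kappa|a_e|\quad(e\in\Sigma),\qquad l_e=|a_e|\quad(e\notin\Sigma).
\]
For a set $O$ of edges, write $l(O)=\sum_{e\in O}l_e$. We regard a function $c$ on the edges as a flow on the dual graph, whose vertices are the faces. Its divergence is $dc$.

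\subsubsection*{The frozen set}
A \emph{frozen set} $S$ is a collection of edges and faces that does not contain $o$, and contains all the edges of each of its faces. Edges and faces outside $S$ are called \emph{free}. Both faces next to a free edge are free. We shall keep $a$ unchanged on $S$ and modify it elsewhere.

Let $W(S)\subset H^1(X;\RR)$ be the space of classes of divergence-free flows supported on the free edges. For a free face $f\ne o$, put
\[
\mu_f=|\beta_f|+\sum_{e\subset\partial f,\ e\in S}|a_e| .
\]
Define
\[
\cost(S)=\sum_{f\ne o\text{ free}}\mu_f+l(\Sigma\cap S)+\Lambda\dim W(S).
\]
We fix a frozen set $S$ of least cost. Comparison with the empty set gives
\begin{equation}\label{eq:cost}
l(\Sigma\cap S)\le\cost(S)\le\Phi+2g\Lambda=\Theta .
\end{equation}

Let $U$ be a set of free faces with $o\notin U$. Let $\bd U$ be the set of free edges with exactly one side in $U$, and put
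\[
s(U)=l(\bd U)-\sum_{f\in U}\mu_f .
\]

\medskip\noindent\textbf{Claim 1.} \emph{Let $O$ be a set of free edges. Let $S'$ be obtained from $S$ by adding $U$, the edges of $U$, and $O$. Then}
\begin{equation}\label{eq:slack}
s(U)+3l(O)\ \ge\ \Lambda\big(\dim W(S)-\dim W(S')\big)\ \ge\ 0 .
\end{equation}
\emph{In particular $s(U)\ge0$.}

\begin{proof}
We compare the first two terms of $\cost(S')$ and $\cost(S)$. The terms $\mu_f$ with $f\in U$ disappear. A newly frozen edge with both sides in $U$ adds nothing. An edge of $\bd U$ adds $l_e$, through its side outside $U$, whether or not that side is $o$. Any other edge of $O$ adds $2|a_e|$ if $e\notin\Sigma$, and $(1+\kappa)|a_e|$ if $e\in\Sigma$. In both cases this is at most $3l_e$. Now use $\cost(S')\ge\cost(S)$ and $W(S')\subset W(S)$.
\end{proof}

\subsubsection*{Rerouting the flux}
Let $\calK$ be the compact convex set of functions $c$ on the edges such that
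\[
c_e=a_e\ \ (e\in S),\qquad |c_e|\le l_e\ \ (e\text{ free}),\qquad dc(f)=\beta_f\ \ (f\ne o\text{ free}).
\]

\medskip\noindent\textbf{Claim 2.} \emph{The set $\calK$ is nonempty. Every $c\in\calK$ satisfies $|c_e|\le|a_e|$ for all $e$, and $\sum_\Sigma|c_e|<\sum_\Sigma|a_e|$.}

\begin{proof}
The last condition defining $\calK$ says that the restriction of $c$ to the free edges has a prescribed divergence $\sigma_f$ at each free $f\ne o$. Here $|\sigma_f|\le\mu_f$. By Claim 1, $|\sum_{f\in U}\sigma_f|\le l(\bd U)$ for every $U$. So $\calK\ne\emptyset$, by Theorem \ref{thm:flows}(1).

The bound $|c_e|\le|a_e|$ is immediate. By \eqref{eq:kappa} and \eqref{eq:cost}, some free edge $e\in\Sigma$ has $a_e\ne0$. On that edge $|c_e|\le\kappa|a_e|<|a_e|$.
\end{proof}

It now suffices to find $c\in\calK$ that is gauge equivalent to $a$, since this contradicts the minimality of $a$.

For $c\in\calK$, the flow $(a-c)/2\pi$ is supported on the free edges. Its divergence does not depend on $c$. The divergence is an integer at every face $f\ne o$, and hence also at $o$, because the divergences sum to zero. Routing along a spanning forest of the free dual graph, we find an integer flow $n$ on the free edges with the same divergence. Put
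\[
K=\Big\{\Big[\frac{a-c}{2\pi}-n\Big]:c\in\calK\Big\}\subset W(S),\qquad \calL=W(S)\cap H^1(X;\ZZ).
\]
The space $W(S)$ is spanned by the classes of cycles of the free dual graph, so $\calL$ is a lattice of full rank in it. If the class belonging to $c$ lies in $\calL$, then $a-c$ is the sum of some $d\theta$ and a $2\pi\ZZ$-valued function. Then $c$ is gauge equivalent to $a$. This finishes the proof when $W(S)=\{0\}$, and in particular in genus zero.

\subsubsection*{The handles}
\noindent\textbf{Claim 3.} \emph{If $W(S)\ne\{0\}$, then $K\cap\calL\ne\emptyset$.}

\begin{proof}
Suppose not. By Theorem \ref{thm:flat}, there is a nonzero linear form $\xi$ on $W(S)$, integer valued on $\calL$, whose oscillation on $K$ is at most $(2g)^{5/2}$.

There is an integer function $z$ on the free edges such that
\[
\xi([b])=\langle z,b\rangle:=\sum_{e\text{ free}}z_eb_e
\]
for every divergence-free flow $b$ supported on the free edges. Indeed, take $z=0$ on a spanning forest, and on each other edge take the value of $\xi$ on the corresponding fundamental cycle. Then
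\begin{equation}\label{eq:osc}
\operatorname{osc}:=\max_{c\in\calK}\langle z,c\rangle-\min_{c\in\calK}\langle z,c\rangle\le2\pi(2g)^{5/2}=\frac\Lambda2 .
\end{equation}

Write $\|z\|=\sum_{e\text{ free}}l_e|z_e|$. For a function $u$ on the free faces, let $d^*u$ be its difference across the free edges, as in Appendix \ref{app:flows}. Apply Theorem \ref{thm:flows}(2) to $z$ and to $-z$. We get integer functions $u,u'$ on the free faces, vanishing at $o$, such that
\[
\operatorname{osc}=\|z-d^*u\|+\|z-d^*u'\|-\sum_{f\ne o}(u'_f-u_f)\,\sigma_f .
\]
Put $w=u'-u$ and $z'=z-d^*u$, so that $z-d^*u'=z'-d^*w$. Let
\[
U=\{f:w_f\ne0\},\qquad O=\{e\text{ free}: d^*w(e)=0,\ z'_e\ne0\}.
\]
On every free edge, $|z'|+|z'-d^*w|\ge|d^*w|$. On $O$ the left side is at least $2$, because $z'$ is an integer. Also $|d^*w|\ge\big|d^*|w|\big|$. Decomposing $|w|$ into its level sets, we obtain
\begin{align*}
\operatorname{osc}&\ge\big\|d^*|w|\big\|-\sum_{f\neq o}|w_f|\,\mu_f+2l(O)\\
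&=\sum_{j\ge1}s(\{|w|\ge j\})+2l(O)\ \ge\ s(U)+2l(O).
\end{align*}
The last step uses that every term of the sum is nonnegative, by Claim 1.

Form $S'$ from $U$ and $O$ as in Claim 1. An edge that is still free has $w=0$ on both sides and is not in $O$, so $z'$ vanishes on it. If $b$ is a divergence-free flow supported on such edges, then
\[
\xi([b])=\langle z,b\rangle=\langle z',b\rangle=0 .
\]
Thus $\xi$ vanishes on $W(S')$, and $\dim W(S')<\dim W(S)$. By \eqref{eq:slack},
\[
\operatorname{osc}\ge\tfrac23\big(s(U)+3l(O)\big)\ge\tfrac23\Lambda .
\]
Since $W(S)\neq\{0\}$, we have $g\ge1$ and $\Lambda>0$. This contradicts \eqref{eq:osc}.
\end{proof}

The proof of Proposition \ref{prop:graph} is complete. \qed

\subsection{Passage to the continuum; proof of Proposition \ref{prop:surface}}\label{sec:surface}

Fix a smooth triangulation of $\Omega$ that has the points $x_j$ among its vertices. Call a point \emph{rational} if its barycentric coordinates are rational. Enumerate the segments that join two rational points of one closed triangle and are straight in barycentric coordinates. For each $N$, choose a linear subdivision of the triangulation in which the first $N$ segments are unions of edges.

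\subsubsection*{The discrete problem}
Close each boundary circle of $\Omega$ with a single face, and let $o$ be the face that closes $\partial D$. We get a closed surface $X$ of genus $g$, as in Step 5.

At each vertex choose a unit vector $\zeta_v\in L_v$ with $\psi(v)=|\psi(v)|\zeta_v$. The choice is arbitrary where $\psi(v)=0$. Let $\Pi_e$ be parallel transport along the edge $e$, and define $a_e\in[-\pi,\pi]$ by
\[
\Pi_e\zeta_{e_-}=e^{ia_e}\zeta_{e_+}.
\]
Then $e^{i\,da(f)}$ is the holonomy around $f$. So $da(f)\equiv\beta_f\pmod{2\pi}$, where $\beta_f=\int_fB$ for a triangle, and $\beta_f=\pm\alpha_j$ for a face that closes a component of $\partial M$. In particular, $\sum_{f\ne o}|\beta_f|\le\Phi$.

Let $c\equiv a-d\theta$ be given by Proposition \ref{prop:graph}, and put $\psi_N(v)=e^{i\theta(v)}\psi(v)$. For the unit vectors $e^{i\theta(v)}\zeta_v$, the phase difference along $e$ is $c_e$. Since $|c_e|\le|a_e|\le\pi$, the law of cosines gives
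\[
|\Pi_e\psi_N(e_-)-\psi_N(e_+)|\le|\Pi_e\psi(e_-)-\psi(e_+)|\le\int_e|\nabla_{\dot e}\psi| .
\]
Summing along any of the first $N$ segments $\gamma$, from $x$ to $y$, we get
\begin{equation}\label{eq:segment}
|\Pi_\gamma\psi_N(x)-\psi_N(y)|\le\int_\gamma|\nabla_{\dot\gamma}\psi| .
\end{equation}
The triangle inequality for angles gives
\begin{equation}\label{eq:angles}
\sum_j\angle\big(\Pi_j\psi_N(x_j),\psi_N(x_{j+1})\big)\le\sum_{e\in\Sigma}|c_e|\le\Theta .
\end{equation}

\subsubsection*{The limit}
Every rational point is a vertex for large $N$, and $|\psi_N|=|\psi|$ there. Along a diagonal subsequence, $\psi_N$ converges at all rational points to a limit $\tilde\psi$. The limit satisfies \eqref{eq:segment} for all rational segments. It therefore extends to a Lipschitz section on each closed triangle. These extensions agree on common sides, where rational points are dense. Clearly $|\tilde\psi|=|\psi|$.

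By continuity, \eqref{eq:segment} holds for $\tilde\psi$ on every segment in a closed triangle. Divide by the length of the segment and let it shrink to a point of differentiability. This gives $|\nabla_Z\tilde\psi|\le|\nabla_Z\psi|$ for every tangent vector $Z$ at that point. The same argument applies along $\partial D$. This proves assertion 2. Since $\psi(x_j)\ne0$, the bound \eqref{eq:angles} passes to the limit and gives assertion 3. \qed

\appendix

\section{Flows and lattices}\label{app:flows}

Consider a finite oriented graph with a distinguished vertex $o$, capacities $l_e\ge0$, and real numbers $\sigma_f$ at the vertices $f\ne o$. Let $dc$ denote the divergence of a flow $c$. Define $d^*$ by $\sum_e(d^*u)_ec_e=\sum_fu_f\,dc(f)$, so that $(d^*u)_e$ is the difference of the values of $u$ at the two ends of $e$. Let $\calK$ be the set of real flows with $|c_e|\le l_e$ for all $e$ and $dc(f)=\sigma_f$ for all $f\ne o$.

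\begin{thm}[{see \cite[Chapters 11 and 12]{Sch03}}]\label{thm:flows}
\leavevmode
\begin{enumerate}
\item The set $\calK$ is nonempty if and only if, for every vertex set $U$ not containing $o$, the number $|\sum_{f\in U}\sigma_f|$ is at most the total capacity of the edges with exactly one end in $U$.
\item If $\calK\ne\emptyset$ and $z$ is an integer function on the edges, then
\[
\max_{c\in\calK}\sum_ez_ec_e=\min_u\Big(\sum_el_e\,|z_e-(d^*u)_e|+\sum_{f\ne o}u_f\sigma_f\Big),
\]
where the minimum is attained among integer functions $u$ with $u_o=0$.
\end{enumerate}
\end{thm}

Part 1 is the Gale--Hoffman form of the max-flow min-cut theorem. Part 2 is linear programming duality combined with the total unimodularity of incidence matrices. Neither part requires $l$ or $\sigma$ to be integral.

\begin{thm}[{Flatness theorem; see \cite[Section VII.8]{Bar02}}]\label{thm:flat}
Let $\calL$ be a lattice of full rank in a real vector space of dimension $n\ge1$. Let $K$ be a nonempty compact convex set disjoint from $\calL$. Then there is a nonzero linear form $\xi$, integer valued on $\calL$, with $\max_K\xi-\min_K\xi\le n^{5/2}$.
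\end{thm}

The theorem is usually stated for sets with nonempty interior. The version above follows by applying it to a small closed neighborhood of $K$.

\section{Zeros of eigenfunctions}

\begin{lem}\label{lem:zeros}
Let $\nu=2$, let $\psi\not\equiv0$ be an eigenfunction of $H_V$, and let $p$ be an interior point. Then $\psi$ vanishes at $p$ to a finite order $k\ge0$. If $k\ge1$, then in an isothermal coordinate centered at $p$ and a unit frame, the lowest Taylor term of $\psi$ has the form $\alpha z^k+\beta\bar z^k$.
\end{lem}

\begin{proof}
In these coordinates $\psi$ is smooth and solves
\[
(\partial_x^2+\partial_y^2)\psi=b_1\partial_x\psi+b_2\partial_y\psi+b_0\psi
\]
with smooth complex coefficients. The strong unique continuation theorem \cite{Aro57} and the connectedness of $M$ show that the order is finite. The right side vanishes to order at least $k-1$. The Laplacian of the lowest Taylor term is homogeneous of degree $k-2$, so it must be zero. The homogeneous harmonic polynomials of degree $k\ge1$ are spanned by $z^k$ and $\bar z^k$.
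\end{proof}

\end{document}
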